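# Homological stability for $\mathrm{GL}_n\mathbb Z$ beyond the rank

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $k$ and all sufficiently large $n$, we show that $\mathrm H_d(\mathrm{GL}_n\mathbb Z,\mathrm{GL}_{n-1}\mathbb Z;\mathbb Z[1/n!])=0$ for $d\le n+k$. The proof uses a resolution of the Steinberg module that continues Bykovskii's presentation to all degrees and has each term induced from bounded rank. We obtain this resolution from the Euclidean algorithm and Minkowski's convex body theorem.

## 1. Introduction

Write $\Gamma_n=\mathrm{GL}_n\mathbb Z$. In low degrees the homology of $\Gamma_n$ is independent of $n$ and is governed by the algebraic K-theory of $\mathbb Z$. Maazen [Ma] proved this in degrees up to about $n/2$. After inverting $2$, Kupers–Miller–Patzt [KMP] reached degrees up to about $n$; see also [BMS]. The rank is a natural barrier here, since the complexes used in these proofs have dimension less than $n$. Moreover, $\mathrm H_5(\Gamma_5,\Gamma_4;\mathbb Q)\ne0$.

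Our main theorem says that, away from the primes up to $n$, the stable range eventually passes the rank by any prescribed amount.

**Theorem A (Stability beyond the rank).** *For every $k\ge0$ there is an $n_0$ such that*
$$\mathrm H_d(\mathrm{GL}_n\mathbb Z,\mathrm{GL}_{n-1}\mathbb Z;\mathbb Z[1/n!])=0\qquad\text{for all } n\ge n_0\text{ and } d\le n+k.$$

**Remark 1.1.** Combined with Maazen's theorem, this gives $\mathrm H_d(\Gamma_n;\mathbb F_\ell)\cong \mathrm H_d(\Gamma_\infty;\mathbb F_\ell)$ for $n\ge n_0$, $d\le n+k$ and all primes $\ell>2d+2$.

**The Steinberg module.** The input to Theorem A comes from the other end of the cohomology. The Steinberg module $\mathrm{St}_n$ is the top reduced homology of the Tits building of $\mathbb Q^n$. By Borel–Serre [BS],
$$\mathrm H^{\binom n2-i}(\mathrm{SL}_n\mathbb Z;\mathbb Q)\cong \mathrm H_i(\mathrm{SL}_n\mathbb Z;\mathrm{St}_n\otimes\mathbb Q).$$
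Church–Farb–Putman [CFP] conjectured that these groups vanish for $n\ge i+2$. The cases $i=0,1,2$ are due to Lee–Szczarba [LS1], Church–Putman [CP] and Brück–Miller–Patzt–Sroka–Wilson [B+]. Deng [D] recently gave a proof for all $i$ using automorphic forms. That method does not see torsion, so we need the syzygies of $\mathrm{St}_n$ themselves.

**Resolving $\mathrm{St}_n$.** Let $\Sigma_r^\pm\subset\Gamma_r$ be the group of signed permutation matrices, and let $\mathrm{sgn}$ be the sign of the underlying permutation. Ash–Rudolph [AR] showed that $\mathrm{St}_n$ is a quotient of $\mathrm{Ind}_{\Sigma_n^\pm}^{\Gamma_n}\mathrm{sgn}$, whose generators $[v_1,\dots,v_n]$ are indexed by the bases of $\mathbb Z^n$. Bykovskii [By] (see [CP, Theorem B]) showed that the kernel is spanned by the elements
$$[v_1,v_2,v_3,\dots]-[v_1,v_1+v_2,v_3,\dots]-[v_1+v_2,v_2,v_3,\dots].\tag{1}$$
Only two basis vectors take part in (1). The same kind of bound holds in every degree.

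**Theorem B (Resolution of $\mathrm{St}_n$).** *There are integers $r(0)\le r(1)\le\cdots$ and $\Gamma_m$-modules $Y_{q,m}$, free over $\mathbb Z$, such that for every $n$ the $\Gamma_n$-module $\mathrm{St}_n$ has a resolution $\cdots\to I_1\to I_0\to\mathrm{St}_n\to0$ with*
$$I_q=\bigoplus_{m\le \min(n,r(q))}\mathrm{Ind}_{\Gamma_m\times\Sigma_{n-m}^\pm}^{\Gamma_n}(Y_{q,m}\otimes\mathrm{sgn}).$$

**The Steinberg monoid.** A *lattice* is a free abelian group of finite rank, and a *line* in it is a summand of rank one. Concatenation of apartments defines products $\mathrm{St}(W)\otimes\mathrm{St}(W')\to\mathrm{St}(W\oplus W')$. This is the Steinberg monoid of Miller–Nagpal–Patzt [MNP]. Its bar complex at a lattice $V$ is given in degree $p$ by
$$\bigoplus_{V=V_1\oplus\cdots\oplus V_p,\ V_i\ne0}\mathrm{St}(V_1)\otimes\cdots\otimes\mathrm{St}(V_p).\tag{2}$$
Let $T_p(V)$ be the homology of this complex.

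**Theorem C (Finiteness).** *For every $p$, the group $T_p(V)$ vanishes once the rank of $V$ is large enough.*

**Remark 1.2.** By Miller–Patzt–Wilson [MPW], Rognes' connectivity conjecture [R] for $\mathbb Z$ says that $T_p(V)=0$ whenever $\operatorname{rank}V>p$. That conjecture holds in ranks at most $4$ and fails for several other Euclidean rings; see [MPP] and [BMP]. We do not prove it, and our bounds are not explicit. We also do not know whether inverting a fixed finite set of primes suffices in Theorem A.

**Our proof of Theorem C.** As in [Ma] and [CP], we order the lines of $V$ by the size of a linear form and add them one at a time. In large rank, the classes created by adding a line $v$ come from $T_p(V/v)$. Division with remainder allows either a positive or a negative remainder, and we use this choice to keep a second linear form small. As a result, the volume of the set of forms that we can keep small doubles with each increase in rank. Minkowski's theorem eventually supplies an integral form with values in $\{0,\pm1\}$, and such a form kills the class.

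**Outline.** The implications run C $\Rightarrow$ B $\Rightarrow$ A. We deduce Theorem B in §2 and Theorem A in §3, leaving Theorem C for §4.

## 2. A resolution of the Steinberg module

We first prove a change-of-rings lemma, which is used again in §4, and then deduce Theorem B from Theorem C.

### 2.1 Algebras graded by summands

Fix a lattice $V$. A *$V$-algebra* $B$ consists of free abelian groups $B(W)$, one for each summand $W\subset V$, with $B(0)=\mathbb Z$. It has products $B(W)\otimes B(W')\to B(W\oplus W')$ whenever the sum is direct and is a summand. These are unital, associative, and graded-commutative with respect to rank. Modules are defined likewise.

Setting all other products equal to zero makes $\bigoplus_W B(W)$ a graded-commutative ring. In any bar complex over this ring, the terms indexed by decompositions of $W$ form a direct summand, and we consider only these summands. Thus Tor groups are again graded by summands and have their usual formal properties. Put $T_p(B)=\mathrm{Tor}^B_p(\mathbb Z,\mathbb Z)$. We say that $M$ is *$t$-bounded* if $M(W)=0$ whenever $\operatorname{rank}W>t$.

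**Lemma 2.1.** *Let $B\to C$ be a surjection of $V$-algebras and let $p\ge2$. Assume that $T_q(B)$ and $T_q(C)$ are $t$-bounded for $q<p$. Set $N_q=\mathrm{Tor}_q^B(\mathbb Z,C)$.*

*(a) $N_q$ is $qt$-bounded for $q\le p-2$.*

*(b) If $\operatorname{rank}W>pt$, there is a natural surjection*
$$\tau\colon T_p(C)(W)\to \mathrm H_{p-1}(\mathbb Z\otimes_B^{L}C\otimes_B^{L}\mathbb Z)(W)$$
*that vanishes on the image of $T_p(B)(W)$.*

*Proof.* We have $N_0=\mathbb Z$. Since $B$ is graded-commutative, its augmentation ideal annihilates $N_q$. By surjectivity, so does that of $C$. The universal coefficient theorem therefore shows that if $N_q$ is $b$-bounded and $s<p$, then $\mathrm{Tor}_s^C(N_q,\mathbb Z)$ and $\mathrm{Tor}_s^B(N_q,\mathbb Z)$ are $(b+t)$-bounded.

Consider the spectral sequence
$$E^2_{s,q}=\mathrm{Tor}_s^C(N_q,\mathbb Z)\Longrightarrow T_{s+q}(B).$$
The group $E^2_{0,q}=N_q$ receives differentials from $E_{s,q-s+1}$ for $2\le s\le q+1$, and what survives lies in $T_q(B)$. Part (a) follows by induction on $q$.

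Now evaluate at $W$. By (a), $E^2_{s,q}$ vanishes for $s<p$ and $q\le p-2$, and so does $T_{p-1}(B)$. Hence $d^p$ is a surjection $T_p(C)\to N_{p-1}$ that kills the image of $T_p(B)$. A second spectral sequence starts with $\mathrm{Tor}_s^B(N_q,\mathbb Z)$ and converges to the homology of $\mathbb Z\otimes_B^LC\otimes_B^L\mathbb Z$. At $W$, its only term in total degree $p-1$ is $N_{p-1}$. Define $\tau$ by composing $d^p$ with the edge map. ∎

### 2.2 The proof of Theorem B

A *frame* of $W$ is a decomposition of $W$ into lines. Let $\Lambda(W)$ be generated by the ordered frames of $W$, with reordering acting by the sign. Concatenation makes $\Lambda$ an algebra, and $\Lambda\to\mathrm{St}$ is onto by [AR].

The bar complex of $\Lambda$ at $W$ is a direct sum over the frames of $W$. Each summand is the complex of ordered partitions of a set of size $\operatorname{rank}W$, which is the shifted reduced chain complex of a sphere. So $T_p(\Lambda)$ is concentrated in rank $p$. By Theorem C and Lemma 2.1(a), each $\mathrm{Tor}_q^\Lambda(\mathbb Z,\mathrm{St})$ is bounded, with a bound independent of the ambient lattice.

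Set $K_0=\mathrm{St}$. Suppose we have constructed a $\Lambda$-module $K_q$, functorial for isomorphisms of lattices, with every $\mathrm{Tor}_i^\Lambda(\mathbb Z,K_q)$ bounded. Then $K_q$ is generated in ranks at most some $r(q)$, which we take to be at least $r(q-1)$. Let $Y_q$ be the part of $K_q$ in these ranks, and let $K_{q+1}$ be the kernel of the surjection onto $K_q$ from the free $\Lambda$-module on $Y_q$. The long exact sequence shows that every $\mathrm{Tor}_i^\Lambda(\mathbb Z,K_{q+1})$ is bounded.

These free modules form a resolution of $\mathrm{St}$. Evaluating it at $\mathbb Z^n$ proves Theorem B, with $Y_{q,m}=Y_q(\mathbb Z^m)$. ∎

## 3. The stability theorem

In this section we deduce Theorem A from Theorem B. We follow the method of Galatius–Kupers–Randal-Williams [GKR], also used in [KMP], of bounding the generators of the algebra of chains on $\bigsqcup_n B\Gamma_n$.

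Throughout, $\Bbbk$ is $\mathbb Q$ or $\mathbb F_\ell$, where $\ell$ is an odd prime larger than every rank under consideration.

### 3.1 Ingredients of the stability theorem

For $\mu\in\mathbb Z^m$ set $|\mu|=\sum|\mu_i|$. Let $V_\mu$ be a $\Gamma_m$-stable lattice in the irreducible representation of $\mathrm{GL}_m\mathbb Q$ with extreme weight $\mu$. The first ingredient extends the sign argument of [CP, §3].

**Lemma 3.1.** *Let $m\ge2$ and let $L$ be a subquotient of the $\Gamma_m$-module $V_\mu\otimes\Bbbk$.*

*(a) If $m\ge r(j)+|\mu|+2$, then $\mathrm H_i(\Gamma_m;\mathrm{St}_m\otimes L)=0$ for $i\le j$.*

*(b) If $m\ge3$ and $|\mu|\le2$, then $\mathrm H_0(\Gamma_m;\mathrm{St}_m\otimes L)=0$.*

*(c) $\mathrm H_i(\Gamma_m;\mathrm{St}_m\otimes\Bbbk)=0$ for $i\le1$.*

*Proof.* The representation $V_\mu\otimes\mathbb Q$ embeds in a tensor product of $|\mu|$ copies of $\mathbb Q^m$ and its dual. Suppose $|\mu|+2\le b\le m$. Each standard basis tensor is fixed by a transposition in $\Sigma_b^\pm$, so the projector onto $\mathrm{sgn}$ kills $V_\mu\otimes\mathbb Q$. The order of $\Sigma_b^\pm$ is invertible in $\Bbbk$, so this projector also kills $L$, and $\mathrm H_*(\Sigma_b^\pm;\mathrm{sgn}\otimes L)=0$. By Shapiro's lemma, $\mathrm H_*(\Gamma_m;I_q\otimes L)=0$ for $q\le j$. This proves (a).

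In (b), each basis tensor is either negated by a sign change or fixed by a transposition. So $(\mathrm{sgn}\otimes L)_{\Sigma_m^\pm}=0$, and [AR] gives the claim.

For (c), the module $\mathrm{Ind}_{\Sigma_m^\pm}^{\Gamma_m}\mathrm{sgn}\otimes\Bbbk$ has no homology. The span of the elements (1) has no coinvariants over $\Bbbk$, because exchanging $v_1$ and $v_2$ negates (1). ∎

Let $\mathbf n=(n_1,\dots,n_s)$ be a composition of $n$. It divides $\{1,\dots,n\}$ into $s$ consecutive *blocks*. Let $P_{\mathbf n}=M_{\mathbf n}\ltimes U_{\mathbf n}$ be the block upper triangular subgroup of $\Gamma_n$, where $M_{\mathbf n}=\prod\Gamma_{n_i}$.

A *shuffle* is a permutation $w$ that is increasing on each block. Its *inversions* are the pairs $x<y$ with $w(x)>w(y)$. Let $V_w$ be a stable lattice in the irreducible representation of $\prod\mathrm{GL}_{n_i}\mathbb Q$ with extreme weight $\sum(e_x-e_y)$, summed over the inversions of $w$.

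The second ingredient is Kostant's theorem [Ko]. Over $\mathbb F_\ell$ it is due to Polo–Tilouine [PT, §3.8], whose result applies to the trivial weight when $\ell\ge n-1$.

**Theorem 3.2.** *The $M_{\mathbf n}$-module $\mathrm H_q(U_{\mathbf n};\Bbbk)$ has the same composition factors as $\bigoplus_w V_w\otimes\Bbbk$, where $w$ runs over the shuffles with $q$ inversions.*

Call a shuffle *uncut* if there is no $0<i<s$ for which it preserves the union of the first $i$ blocks. Let $\mathcal G_w$ be the multigraph with one vertex for each block and one edge for each inversion.

**Lemma 3.3.** *Let $s\ge2$, and let $w$ be an uncut shuffle with $q$ inversions. Assume that every vertex of $\mathcal G_w$ has even valence.*

*(a) We have $q-s+1\ge s/4$. In particular $q\ge s$.*

*(b) If $q=s$, then every valence is $2$ and $n\le n_1+n_s+3$.*

*Proof.* If $(x,y)$ is an inversion and $x<z<y$, then $(x,z)$ or $(z,y)$ is an inversion. Hence:

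$(*)$ a block lying between the ends of an edge is adjacent to one of those ends.

Since $w$ is uncut, it follows that $\mathcal G_w$ is connected. Since all valences are even, every vertex lies on a cycle.

We claim that a shortest cycle through a given vertex has length at most $4$. This is a standard property of cocomparability graphs, and we recall the proof. Suppose the length is at least $5$. The cycle has no chords, so the non-neighbors of any vertex $c$ on it form a path. By $(*)$ they are either all greater than $c$ or all smaller. Color $c$ according to which holds. Non-adjacent vertices receive different colors, so the complement of the cycle is bipartite. But that complement is a pentagon or contains a triangle, a contradiction.

Repeatedly choosing such a cycle through a vertex not yet used produces at least $s/4$ independent cycles. This proves (a).

If $q=s$, then $\mathcal G_w$ is a single cycle, so $s\le4$. Deleting any block other than the first or last leaves it connected, so some inversion passes over that block. Thus $w$ preserves no set $\{1,\dots,x\}$ with $n_1\le x\le n-n_s$. Each of the corresponding simple transpositions occurs in a reduced word for $w$. Therefore $n-n_1-n_s+1\le q\le4$. ∎

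### 3.2 The bar construction

Block sum makes $\mathbf G=\bigoplus_nC_*(\Gamma_n;\Bbbk)$ a differential graded algebra with a second grading by rank.

**Proposition 3.4.** *There is a nondecreasing function $f$, independent of $\Bbbk$, with $f(0)=7$ and the following property. If $n\ge2$ and $\mathrm{Tor}^{\mathbf G}_{n+e+1}(\Bbbk,\Bbbk)$ is nonzero in rank $n$, then $e\ge0$ and $n\le f(e)$.*

*Proof.* There are three steps.

**Step 1.** *We filter $\mathbf G$ by parabolic subgroups.*

Let $\mathcal P_n$ be the poset of flags of proper nonzero summands of $\mathbb Z^n$. We include the empty flag, so $\mathcal P_n$ is contractible. For $n,n'>0$, define $\mathcal P_n\times\mathcal P_{n'}\to\mathcal P_{n+n'}$ by
$$(F,F')\mapsto F\cup\{\mathbb Z^n\}\cup(\mathbb Z^n\oplus F').$$
This product is associative and equivariant. So the chains on the Borel constructions of the $\mathcal P_n$ form an algebra quasi-isomorphic to $\mathbf G$.

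Filter this algebra by the number of successive quotients of the smallest flag in a simplex. That number is additive under products, and the filtration is finite in each rank. If $F$ has type $\mathbf n$, the Solomon–Tits theorem shows that the homology of $(\mathcal P_{\ge F},\mathcal P_{>F})$ is $\mathrm{St}_{\mathbf n}=\Bbbk\otimes\bigotimes_i\mathrm{St}_{n_i}$, in degree $n-s$. The homology of the associated graded algebra is therefore
$$\mathbf E=\bigoplus_{\mathbf n}\mathrm H_*(P_{\mathbf n};\mathrm{St}_{\mathbf n})[n-s].$$
Its product is induced by the inclusions $P_{\mathbf n}\times P_{\mathbf n'}\to P_{\mathbf n\mathbf n'}$.

**Step 2.** *The algebra $\mathbf E$ is free.*

For $0<i<s$, let $\pi_i$ be the endomorphism of $P_{\mathbf n}$ that deletes the entries linking the first $i$ blocks to the others. These are commuting idempotents, and they induce the identity on $M_{\mathbf n}$. Use a superscript $c$ for their common kernel on homology.

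By the Künneth theorem, each joint eigenspace of the $\pi_i$ is the tensor product of these common kernels over the pieces of a subdivision of $\mathbf n$. So $\mathbf E$ is the tensor algebra on $\mathbf E^c$, and $\mathrm{Tor}^{\mathbf E}(\Bbbk,\Bbbk)=\Bbbk\oplus\mathbf E^c[1]$.

The spectral sequences of the filtered bar construction now show that $\mathbf E^c$ is nonzero in rank $n$ and degree $n+e$. The $\pi_i$ also act on the Hochschild–Serre spectral sequence of $P_{\mathbf n}$. Hence there are $\mathbf n$, $j$ and $q$ with
$$\mathrm H_j\big(M_{\mathbf n};\mathrm{St}_{\mathbf n}\otimes \mathrm H_q(U_{\mathbf n};\Bbbk)^c\big)\ne0,\qquad e=q-s+j.\tag{3}$$

**Step 3.** *We bound $n$.*

The eigenspace decomposition of $\mathrm H_*(U_{\mathbf n};\Bbbk)$ has the same form as the factorization of a shuffle into uncut shuffles. By Theorem 3.2 and induction on $s$, the composition factors of $\mathrm H_q(U_{\mathbf n};\Bbbk)^c$ are those of the $V_w\otimes\Bbbk$ with $w$ uncut. So (3) remains nonzero with coefficients in $\mathrm{St}_{\mathbf n}\otimes L$, for some composition factor $L$ of one such $V_w\otimes\Bbbk$.

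The central element $-1\in\Gamma_{n_i}$ acts trivially on $\mathrm{St}_{\mathbf n}$, and it acts on $L$ by the parity of the valence of block $i$. Central elements act trivially on homology, so all valences are even. Also, the restriction $\mu$ of the extreme weight of $V_w$ to a block has $|\mu|$ at most the valence of that block.

If $s=1$, then $q=0$, and Lemma 3.1(c) gives $e=j-1\ge1$. If $s\ge2$, then Lemma 3.3(a) gives $e\ge j\ge0$. In both cases
$$j\le e+1,\qquad s\le4e+4,\qquad q\le5e+4.$$
Applying Lemma 3.1(a) to each factor $\Gamma_{n_i}$ of $M_{\mathbf n}$ gives $n_i\le r(e+1)+q+1$. This bounds $n$ in terms of $e$.

Finally, if $e=0$, then $s\ge2$, $q=s$ and $j=0$. Every valence is then $2$, so $n_i\le2$ by Lemma 3.1(b). Lemma 3.3(b) gives $n\le7$. ∎

### 3.3 The proof of Theorem A

Fix $n$, and work modulo ranks greater than $n$. Block sum is symmetric monoidal, so $\mathbf G$ is an $E_\infty$-algebra. Only operations of arity at most $n$ matter, and $n!$ is invertible in $\Bbbk$. The characteristic zero theory [KM], [FHT] therefore applies unchanged.

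Thus $\mathbf G$ is equivalent to a minimal model $(\operatorname{Sym}Z,\partial)$, a free graded-commutative algebra with decomposable differential, and
$$\mathrm{Tor}^{\mathbf G}(\Bbbk,\Bbbk)\cong\operatorname{Sym}(Z[1]).$$
There is a single generator $\sigma$ of rank one. It has degree zero, and multiplication by it is the stabilization map. Let $Z'$ be the span of the other generators. Dividing by $\sigma$ gives
$$\mathrm H_*(\Gamma_m,\Gamma_{m-1};\Bbbk)\cong \mathrm H_*(\operatorname{Sym}Z')_m\qquad(m\le n).\tag{4}$$

Define the *excess* of a homogeneous element to be its degree minus its rank. By Proposition 3.4, each generator in $Z'$ has some excess $e\ge0$ and rank at most $f(e)$. In particular, (4) vanishes in degrees below $m$.

It remains to control the generators of excess zero, which have rank $m\le7$. They are cycles in $\operatorname{Sym}Z'$, since nothing there has negative excess. By minimality, their span injects into $\mathrm H_m(\Gamma_m,\Gamma_{m-1};\Bbbk)$. The integral homology of $\Gamma_m$ is finitely generated in each degree, so the number of these generators is at most a constant $b$ independent of $\Bbbk$.

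We now use the known low-rank computations [So], [LS2], [EGS]:

- $\mathrm H_m(\Gamma_m;\mathbb Q)=0$ for $m=1,2,3,4,6$;
- $\mathrm H_5(\Gamma_5;\mathbb Q)\cong \mathrm H_5(\Gamma_6;\mathbb Q)\cong\mathbb Q$.

The map between the last two groups is onto, because (4) vanishes in degree $5$ for $m=6$. So it is an isomorphism. It follows that $\mathrm H_m(\Gamma_m,\Gamma_{m-1};\mathbb Q)=0$ for $m=2,4,6$. The same then holds over $\mathbb F_\ell$ for all $\ell$ greater than some $\ell_0$.

Choose $n_0>\max(\ell_0,\,7b+kf(k))$, and suppose $\ell>n\ge n_0$. Every generator of excess zero has odd degree, so it occurs at most once in a nonzero monomial. A monomial of excess at most $k$ has at most $k$ other factors. Its rank is therefore at most $7b+kf(k)<n$. By (4),
$$\mathrm H_d(\Gamma_n,\Gamma_{n-1};\mathbb F_\ell)=0\qquad\text{for } d\le n+k.$$
This holds for every prime $\ell>n$, and the integral groups are finitely generated. Theorem A follows. ∎

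## 4. Finiteness for the Steinberg monoid

We now prove Theorem C. In §4.1 we describe the effect of adding one line. In §4.2 and §4.3 we introduce the sets of lines needed for the induction, which is carried out in §4.4. We use the same letter for a line and for either of its generators.

### 4.1 Adding a line

Let $\mathcal S$ be a set of lines in $V$. For a summand $W$, let $A_{\mathcal S}(W)\subset\mathrm{St}(W)$ be the span of the rational apartment classes all of whose lines lie in $\mathcal S$. These groups form a $V$-algebra. Write $B_*(\mathcal S;W)$ for its bar complex at $W$, defined as in (2), and $T_p(\mathcal S;W)$ for the homology. This complex is zero if $\mathcal S$ lies in a proper summand of $W$.

For a line $v\notin\mathcal S$, let $\mathcal S/v$ be the set of lines of $V/v$ that contain the image of a member of $\mathcal S$. If $v\subset W$, there is an exact sequence
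$$0\to A_{\mathcal S}(W)\to A_{\mathcal S\cup v}(W)\to A_{\mathcal S/v}(W/v)\to0,\tag{5}$$
in which $[u_1,\dots,u_r,v]\mapsto[\bar u_1,\dots,\bar u_r]$.

Indeed, for finite $\mathcal S$, the $W$-components of the Orlik–Solomon algebras form such a sequence by deletion–restriction [OT, Theorem 3.65]. In particular, these components inject as $\mathcal S$ grows. Their union is $\mathrm{St}(W)$, by Lee–Szczarba's presentation [LS1, §3]. So they equal the groups $A_{\mathcal S}(W)$, and the general case of (5) follows by taking unions.

Say that $v$ is *admissible* for $\mathcal S$ if every line in $\mathcal S/v$ is the isomorphic image of a line in $\mathcal S$. Put
$$E(\mathcal S,v)=B_*(\mathcal S\cup v;V)/B_*(\mathcal S;V).$$

**Lemma 4.1.** *Let $v$ be admissible for $\mathcal S$, and assume that $A_{\mathcal S/v}$ is generated in rank one. Let $p\ge2$, and assume that $T_q(\mathcal S;-)$ and $T_q(\mathcal S/v;-)$ are $t$-bounded for $q<p$. If $\operatorname{rank}V>pt+1$, there is a surjection*
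$$\tau\colon T_p(\mathcal S/v;V/v)\to \mathrm H_p(E(\mathcal S,v)).$$
*It is natural for inclusions of such sets $\mathcal S$. It kills the image of $T_p(\mathcal S;H)$ for every complement $H$ of $v$.*

*Proof.* A *lift* of a summand $\bar W\subset V/v$ is a subgroup of $V$ that maps isomorphically onto $\bar W$. Define $(V/v)$-algebras
$$B(\bar W)=\bigoplus_{W\text{ a lift of }\bar W}A_{\mathcal S}(W),\qquad C=A_{\mathcal S/v}.$$
Our hypotheses make the projection $B\to C$ surjective. Also $T_q(B)(\bar W)=\bigoplus_WT_q(\mathcal S;W)$, summed over lifts.

A decomposition $V=V_1\oplus\cdots\oplus V_r$ contributes to $E(\mathcal S,v)$ only if some $V_i$ contains $v$. Such a decomposition amounts to a decomposition of $V/v$ with one distinguished, possibly zero, summand $V_i/v$, together with lifts of all the others. By (5), the distinguished factor is $C(V_i/v)$.

After adjusting signs, $E(\mathcal S,v)$ is therefore the bar complex computing $\mathbb Z\otimes_B^LC\otimes_B^L\mathbb Z$ at $V/v$, shifted up by one. Now apply Lemma 2.1(b). ∎

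### 4.2 Sets of finite depth

**Definition 4.2.** A set of lines has *depth $0$* if it consists of all the lines in some summand. A set $\mathcal S$ has *depth at most $h+1$* if it has a well-ordering such that each $v\in\mathcal S$ is admissible for $\mathcal S_{<v}$ and $\mathcal S_{<v}/v$ has depth at most $h$.

Bounds on depth pass to initial segments of such an ordering and to intersections with summands.

Depth $0$ implies depth at most $1$. To see this, take a nonzero integral form $F$ on the summand. List the lines of $\ker F$ first, using induction on rank, and then the others by increasing $|F|$. If $F(v)\ne0$, every primitive vector modulo $v$ has a lift $u$ with $|F(u)|\le|F(v)|/2$, as required.

**Lemma 4.3.**

*(a) If $\mathcal S$ has finite depth, then $A_{\mathcal S}$ is generated in rank one.*

*(b) Assume that Theorem C holds in degrees less than $p$. For each $h$ there is a $t$ such that $T_q(\mathcal S;-)$ is $t$-bounded for all $q<p$ and all $\mathcal S$ of depth at most $h$.*

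*Proof.* For (a), induct on rank and then along the well-ordering. The quotient in (5) is spanned by frames of $W/v$ with lines in $\mathcal S_{<v}/v$. By admissibility, each of these lifts to lines of $\mathcal S_{<v}$ that form a frame of $W$ together with $v$.

For (b), the cases $q\le1$ follow from (a). Induct on $q$ and then on $h$. The case $h=0$ is the assumption. In the inductive step, Lemma 4.1 shows that in sufficiently large rank, $\mathrm H_q(E(\mathcal S_{<v},v))$ is a quotient of $T_q(\mathcal S_{<v}/v;V/v)=0$. The rank required depends only on $q$ and $h$. Induction along the well-ordering gives $T_q(\mathcal S;V)=0$. The same argument applies to each summand of $V$. ∎

### 4.3 Strips

For a rational linear form $G$ on $V$, define the *strip*
$$\mathcal S(G)=\{\text{lines } u : |G(u)|<1\}.$$

**Lemma 4.4.** *If $\mathcal S(G)\subset\mathcal T\subset\mathcal S(G/2)$, then $\mathcal T$ has depth at most $1$.*

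*Proof.* List the lines of $\ker G$ first, and then the rest of $\mathcal T$ by increasing $|G|$. If $v\in\mathcal T$ and $G(v)\ne0$, every primitive vector of $V/v$ has a lift $u$ with $|G(u)|\le|G(v)|/2<1$. This $u$ lies in $\mathcal T$ and precedes $v$. ∎

Now fix a nonzero integral form $F$ on $V$. Well-order the lines outside $\ker F$ so that $|F|$ is nondecreasing. For such a line $v$, let $\mathcal L_v$ consist of the lines in $\ker F$ and the lines preceding $v$. For a rational form $G$, set
$$G_v=G-\frac{G(v)}{F(v)}F.$$
This is a form on $V/v$. The next lemma is where we use the choice between two remainders.

**Lemma 4.5.** *The set $\mathcal S=\mathcal S(G)\cap\mathcal L_v$ has depth at most $2$. If $|G(v)|<1$, then $v$ is admissible for $\mathcal S$ and*
$$\mathcal S(G_v)\subset\mathcal S/v\subset\mathcal S(G_v/2).$$

*Proof.* Assume that $|G(v)|<1$. For $u\in V$ with image $\bar u\in V/v$, we have
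$$G(u)=G_v(\bar u)+G(v)\frac{F(u)}{F(v)}.\tag{6}$$
Let $\bar u$ be primitive with $|G_v(\bar u)|<1$. Consider its lifts with $|F(u)|<|F(v)|$. Either there is one with $F(u)=0$, or there are two on which $F$ has opposite signs. We can therefore choose such a lift so that the product of the two terms on the right of (6) is at most zero. Both terms have absolute value less than $1$, so $|G(u)|<1$. Thus every line of $\mathcal S(G_v)$ is the isomorphic image of a line of $\mathcal S$.

Conversely, if $u\in\mathcal S$, then (6) gives $|G_v(\bar u)|<2$. This proves the second inclusion. If $\bar u$ is not primitive, the same inequality puts its line in $\mathcal S(G_v)$. So $v$ is admissible.

For the statement about depth, first order the lines of $\mathcal S$ in $\ker F$ using Lemma 4.4. Then apply what we have just proved, together with Lemma 4.4, to each of the remaining lines. ∎

Taking $G=0$ shows that $\mathcal L_v$ has depth at most $2$ and that $\mathcal L_v/v$ consists of all lines of $V/v$.

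### 4.4 The proof of Theorem C

We induct on $p$. Lemma 4.3(a) covers $p\le1$, so let $p\ge2$. Let $t$ be given by Lemma 4.3(b) for $h=2$, and set $m=pt+1$. If $\operatorname{rank}V>m$, then Lemma 4.1 applies to $(\mathcal S(G)\cap\mathcal L_v,\,v)$ whenever $|G(v)|<1$.

Write $X(V;G)$ for the image of $T_p(\mathcal S(G);V)$ in $T_p(V)$. Normalize volume on $V^*\otimes\mathbb R$ so that $V^*$ has covolume one. A set $\mathcal F$ of rational forms is *$c$-dense* if it meets every open convex set that is symmetric about $0$ and has volume at least $c$. Consider the following statement.

> $\mathrm P(n,c)$: if $V$ has rank $n$ and $\mathcal F$ is $c$-dense, then $T_p(V)=\sum_{G\in\mathcal F}X(V;G)$.

This becomes stronger as $c$ grows. The proof has three steps.

**Step 1.** *$\mathrm P(m,c)$ holds for some $c>0$.*

The chain complex of the Tits building is a finite right resolution of the Steinberg module by permutation modules. These have finitely many orbits and arithmetic stabilizers, so they are of type $\mathrm{FP}_\infty$. Hence the Steinberg modules are of type $\mathrm{FP}_\infty$, and so is every term of (2) as a $\mathrm{GL}(V)$-module.

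Since $m>t$, the complex (2) for $V=\mathbb Z^m$ has no homology below degree $p$. So $T_p(\mathbb Z^m)$ is generated over $\Gamma_m$ by finitely many classes $\xi_i$.

Cycles representing the $\xi_i$ involve only finitely many lines $u$. Let $\Pi$ be a bounded open convex set, symmetric about $0$, on which $|G(u)|<1$ for all these $u$. Let $c>0$ be its volume. For $\gamma\in\Gamma_m$, the set $\gamma\Pi$ also has volume $c$, so it contains some $G\in\mathcal F$. For this $G$ we have $\gamma\xi_i\in X(V;G)$.

**Step 2.** *If $n>m$, then $\mathrm P(n-1,c)$ implies $\mathrm P(n,2c)$.*

Let $V$ have rank $n$ and let $\mathcal F$ be $2c$-dense. Choose $F$ and the well-ordering as in §4.3. For a line $v$ outside $\ker F$, put
$$\mathcal F_v=\{G_v: G\in\mathcal F,\ |G(v)|<1\}.$$
We claim that $\mathcal F_v$ is $c$-dense. Since $v$ is primitive, the map $G\mapsto(G(v),G_v)$ preserves volume. So if $\Pi\subset(V/v)^*\otimes\mathbb R$ is open, convex and symmetric with volume at least $c$, then the preimage of $(-1,1)\times\Pi$ has volume at least $2c$. It therefore meets $\mathcal F$, which proves the claim.

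Let $Y=\sum_{G\in\mathcal F}X(V;G)$. We show by induction on $v$ that the image of $T_p(\mathcal L_v\cup v;V)$ in $T_p(V)$ lies in $Y$.

Take $\xi\in T_p(\mathcal L_v\cup v;V)$. By Lemma 4.1, its image in $\mathrm H_p(E(\mathcal L_v,v))$ is $\tau(\eta)$ for some $\eta\in T_p(V/v)$. By $\mathrm P(n-1,c)$, the class $\eta$ is a finite sum of images of classes
$$\eta_i\in T_p\big(\mathcal S((G_i)_v);V/v\big),\qquad G_i\in\mathcal F,\quad|G_i(v)|<1.$$
Set $\mathcal S_i=\mathcal S(G_i)\cap\mathcal L_v$. Lemma 4.5 gives $\mathcal S((G_i)_v)\subset\mathcal S_i/v$, so $\eta_i$ determines a class $\tau(\eta_i)\in \mathrm H_p(E(\mathcal S_i,v))$. Since $\mathcal S_i$ has depth at most $2$ and $n>t$, we have $T_{p-1}(\mathcal S_i;V)=0$. Therefore $\tau(\eta_i)$ lifts to a class $\xi_i\in T_p(\mathcal S_i\cup v;V)$.

As $\mathcal S_i\cup v\subset\mathcal S(G_i)$, the image of $\xi_i$ in $T_p(V)$ lies in $Y$. By naturality of $\tau$, the difference $\xi-\sum\xi_i$ comes from $T_p(\mathcal L_v;V)$. This group is zero if $v$ is the first line outside $\ker F$. Otherwise it is the colimit of the groups already treated. So the image of $\xi$ lies in $Y$.

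Every class in $T_p(V)$ involves only finitely many lines, so $Y=T_p(V)$.

**Step 3.** *If $n>m$ and $\mathrm P(n,c)$ holds for some $c>1$, then $T_p(\mathbb Z^n)=0$.*

Let $V=\mathbb Z^n$. By Minkowski's convex body theorem, the set $\{F/2: 0\ne F\in V^*\}$ is $c$-dense. It therefore suffices to prove that $T_p(\mathcal S(F/2);V)=0$ for each nonzero integral form $F$.

Use $F$ to define the sets $\mathcal L_v$. The strip $\mathcal S(F/2)$ is obtained from the lines of $\ker F$ by successively adding the lines $v$ with $|F(v)|=1$. For such a $v$, the summand $\ker F$ is a complement of $v$, and all its lines lie in $\mathcal L_v$. So $T_p(\mathcal L_v;\ker F)\to T_p(V/v)$ is an isomorphism. Lemma 4.1 then gives $\mathrm H_p(E(\mathcal L_v,v))=0$. The bar complex at $V$ is zero before any such $v$ is added, so $T_p(\mathcal S(F/2);V)=0$.

Steps 1 and 2 give $\mathrm P(m+r,2^rc)$ for all $r\ge0$. By Step 3, $T_p(\mathbb Z^{m+r})=0$ for every $r\ge1$ with $2^rc>1$. This proves Theorem C. ∎
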